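\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rs}{\widehat{\C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Def}{\operatorname{Def}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Irreducibility of polynomial loci with periodic critical orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prescribing periodic orbits for some, but not all, of the critical points of a complex polynomial defines an algebraic variety. We show that this variety is irreducible in every degree; the cubic case, asked by Milnor, is a theorem of Arfeux and Kiwi. We also show that the associated deformation spaces of Epstein are contractible, and that in each degree $d\ge3$ the rational maps with a critical point of given period form an irreducible variety.
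\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{secn:intro}

A \emph{portrait} $\Pi$ is a finite set of labels $Y=P\sqcup C$, with $P\neq\emptyset$, together with a map $\tau:P\to P$ and weights $e:Y\to\{1,2,\ldots\}$ satisfying $e\ge2$ on $C$. Labels of weight at least two are \emph{critical}, and labels in $C$ are \emph{free}. The \emph{degree} is $d:=1+\sum_{y}(e(y)-1)$, which we assume is at least $2$. We read $\Pi$ as a list of conditions on a polynomial of degree $d$: the points labelled by $P$ must move according to $\tau$, while nothing is asked of the orbits of the free critical points. Two classes of portraits concern us.

\begin{defn}
A portrait is \emph{periodic} if $\tau$ is a permutation and each of its cycles contains a critical label. It is \emph{admissible} if each cycle of $\tau$ contains a critical label, with at most one exception, of length one.
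\end{defn}

The polynomials meeting these conditions form an algebraic variety. Milnor \cite{milnor:cubic} asked whether it is irreducible for cubic polynomials with one periodic critical point, and Arfeux and Kiwi \cite{AK} proved that it is. Theorem~\ref{thm:main} below gives the same answer for every periodic portrait with a free label. The proof compares the variety with a topological model, and we begin by describing both.

\subsection{The variety}
Fix a label $o\in P$. For $S=P$ or $Y$, let $E_S:=\{x\in\C^S:x_o=0\}$, and let $\Conf_S\subset E_S$ be the set of points with distinct coordinates. For $x\in E_Y$ put
\[
p_x(z):=d\int_0^z\prod_{y\in Y}(s-x_y)^{e(y)-1}\,ds,\qquad f_x:=p_x+x_{\tau o}.
\]
The variety of $\Pi$ is
\[
\cV:=\{x\in E_Y:\ x|_P\in\Conf_P,\ \ f_x(x_a)=x_{\tau a}\text{ for all }a\in P\}.
\]
Its points are the marked monic polynomials with portrait $\Pi$, translated so that $o$ sits at the origin. Let $\cV^\circ\subset\cV$ be the Zariski open set on which the \emph{free critical values} $f_x(x_j)$, $j\in C$, differ from one another and from all $x_a$, $a\in P$.

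\subsection{The topological model}
Extend $\tau$ by the identity on $C$, and set
\[
\cW:=\{(x,w)\in\Conf_Y\times\Conf_Y:\ p_x(x_y)+w_{\tau o}=w_{\tau y}\text{ for all }y\in Y\}.
\]
So a point of $\cW$ is a monic polynomial carrying a source configuration $x$ to an unrelated target configuration $w$. With $\cM:=\Conf_P$, we have a correspondence
\[
\phi,\rho:\cW\to\cM,\qquad \phi(x,w):=w|_P,\quad \rho(x,w):=x|_P,
\]
and $(x,w)\mapsto x$ identifies $\{\phi=\rho\}$ with $\cV^\circ$. The model replaces this equation by a path:
\[
\cE:=\{(m,\gamma):\ m\in\cW,\ \gamma:[0,1]\to\cM\text{ continuous},\ \gamma(0)=\phi(m),\ \gamma(1)=\rho(m)\}.
\]
We give paths the uniform topology, and embed $\cV^\circ$ in $\cE$ using constant paths.

\subsection*{Main results}

\begin{thm}\label{thm:main}
If $\Pi$ is periodic and $C\neq\emptyset$, then $\cV$ is irreducible, of dimension $\#C$.
\end{thm}

In particular, for $1\le k\le d-2$ and any $n_1,\ldots,n_k$, the polynomials of degree $d$ having critical points $c_1,\ldots,c_k$ on disjoint cycles of exact periods $n_1,\ldots,n_k$ form an irreducible variety. The theorem also allows multiple critical points, and several critical points on one cycle. It is deduced from the following comparison.

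\begin{thm}\label{thm:homotopy}
If $\Pi$ is admissible, then $\cV^\circ$ is smooth and Zariski dense in $\cV$, and the inclusion $\cV^\circ\hookrightarrow\cE$ is a weak homotopy equivalence. Hence the irreducible components of $\cV$ correspond bijectively to the path components of $\cE$.
\end{thm}

We now relate these statements to earlier work.

Arfeux and Kiwi treat the case $d=3$, $k=1$, by joining every escape region of the curve to a distinguished one. Our argument is different and includes that case. For $d\ge4$ we know of no earlier irreducibility theorem covering arbitrary periods, even for the curves of quartic polynomials with two periodic critical points. Buff, Epstein and Koch \cite{BEK} used arithmetic methods to prove irreducibility of the curves of cubic polynomials, and of quadratic rational maps, with a prefixed critical point.

The plan of comparing such a variety with a space of topological maps is due to Rees \cite{rees}. She carried it out for quadratic rational maps, where Levy cycles make the two spaces differ. Bartholdi \cite{bartholdi} proved that the topological space is connected for bicritical maps with a periodic critical point.

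\subsection{Contraction}
The idea behind Theorem~\ref{thm:homotopy} comes from Parry and Pilgrim \cite{PP}. Instead of iterating one Thurston map, they pull back by all members of a Hurwitz class, in any order. If the linear maps governing degeneration have joint spectral radius less than one, then a compact subset of moduli space is backward invariant, and lifted paths shrink geometrically \cite[Theorem 1.1 and \S\S6--7]{PP}. They verify this for topological polynomials under the condition that we call admissibility \cite[Theorem 1.4]{PP}.

An estimate that holds for all compositions is what free critical points call for, since their values change from one pullback to the next. We prove such an estimate directly in \S\ref{secn:trap}. The new difficulty is that $\phi$ has fibers of positive dimension, so paths have no canonical lift. We use S\l odkowski's theorem to carry the free critical values along at no cost in contraction.

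\subsection{Deformation spaces}
Suppose $\#P\ge2$, $x\in\cV^\circ$ and $f=f_x$. Let $A:=x(P)\cup\{\infty\}$, and let $B$ be the union of $A$ and the free critical values. There are two maps $\Teich(\rs,B)\to\Teich(\rs,A)$: pulling back by $f$, and forgetting $B-A$. Epstein's \emph{deformation space} $\Def^B_A(f)$ is the set where they agree \cite{epstein}. He asked whether such spaces are contractible. For quadratic rational maps they need not be \cite{FKS}, and they can be disconnected \cite{HK}. In our setting the answer is positive.

\begin{cor}\label{cor:def}
If $\Pi$ is admissible, then $\Def^B_A(f)$ is contractible. The component of $\cV^\circ$ through a point $m$ is aspherical, with fundamental group
\[
\{g\in\pi_1(\cW,m):\ \phi_*g=\rho_*g\}.
\]
\end{cor}

\subsection{Rational maps}
Ramadas \cite{ramadas} showed that each component of the curve $\mathrm{Per}_n(0)$ of quadratic rational maps meets the polynomial locus. The same strategy, combined with Theorem~\ref{thm:main}, gives the following.

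\begin{cor}\label{cor:rat}
Let $d\ge3$ and $n\ge1$. The variety of pairs $(f,c)$, where $f$ is a rational map of degree $d$ and $c$ is a critical point of exact period $n$, is irreducible.
\end{cor}

\subsection{Notes}
\begin{enumerate}
\item Corollary~\ref{cor:rat} does not reach Milnor's question for $d=2$ \cite{milnor:quad}, because a quadratic polynomial has no critical point to spare.
\item We do not prove irreducibility for portraits with strictly preperiodic labels. For the admissible ones, Theorem~\ref{thm:homotopy} reduces the question to a topological one.
\end{enumerate}

\subsection{Outline}
\begin{itemize}
\item \S\ref{secn:corr} establishes the algebraic properties of $\cW$ and $\cV$.
\item \S\ref{secn:trap} constructs an invariant compact set and lifts holomorphic discs.
\item \S\ref{secn:paths} builds a contracting rule for lifting paths and proves Theorem~\ref{thm:homotopy}.
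\item \S\ref{secn:conn} shows that $\cE$ is connected, which gives Theorem~\ref{thm:main}.
\item \S\ref{secn:cors} proves the two corollaries, and \S\ref{secn:ex} gives examples.
\end{itemize}

\subsection{Notation and conventions}
The unit disc is $\D$, and $|\cdot|$ on $E_S$ is the maximum norm. A \emph{diagonal} is a hyperplane on which two coordinates agree. The path $\alpha\cdot\beta$ runs through $\alpha$ first. If $\#P=1$, then $\cV=E_Y$ and $\cV^\circ=\cW=\cE$, and both theorems are immediate. So we assume $\#P\ge2$.

\section{The Hurwitz correspondence of a portrait}\label{secn:corr}

Define $H:E_Y\to E_Y$ by $H(x)_y:=p_x(x_y)$. It is homogeneous of degree $d$. Parts (1) and (2) of the next lemma are well known: $H$ is a marked version of the Lyashko--Looijenga map, and it underlies Koch's endomorphisms \cite{koch}.

\begin{lem}\label{lem:H}\
\begin{enumerate}
\item There is a constant $c_0$ with $|x|^d\le c_0|H(x)|$. So $H$ is a finite map, and it sends each intersection of diagonals onto itself.
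\item $H$ is a local biholomorphism at each point of $\Conf_Y$.
\item For each $R$ there is $L$ such that, if $|x|\le R$ and $\delta:=|x_y-x_{y'}|>0$, then:
\begin{enumerate}
\item $|H(x)_y-H(x)_{y'}|\le L\delta$;
\item $|H(x)_y-H(x)_{y'}|\le L\delta^2$ if $y$ or $y'$ is critical;
\item if $H(x)_y=H(x)_{y'}$, then $p_x$ has a critical value different from $H(x)_y$ and within $L\delta^2$ of it.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $H(x)=0$, then $0$ is the only critical value of $p_x$, and $p_x(0)=0$. So $p_x=z^d$ and $x=0$. Homogeneity gives the inequality. An intersection of diagonals is mapped into itself, hence onto itself by finiteness.

(2) Let $\dot x$ lie in the kernel of the derivative, and let $\dot p$ be the resulting variation of $p:=p_x$. Then $\deg\dot p\le d-1$, and
\[
\dot p(x_y)+p'(x_y)\dot x_y=0\quad(y\in Y),\qquad
\dot p'=-p'\sum_y\frac{(e(y)-1)\dot x_y}{z-x_y}.
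\]
Thus $\dot p$ vanishes to order at least $e(y)-1$ at each $x_y$, and so $\dot p=\kappa p'$ for a constant $\kappa$. The second equation now gives $\dot x_y=-\kappa$ for critical $y$, and the first gives the same for the other $y$. Since $\dot x_o=0$, we get $\dot x=0$.

(3) Parts (a) and (b) follow from Taylor's formula. In (c), the polynomial $p_x-H(x)_y$ vanishes at both ends of the segment $[x_y,x_{y'}]$. So $p_x$ maps this segment into the open disc of radius $L\delta^2$ about $H(x)_y$, for suitable $L$. If the disc held no critical value other than its center, each component of its preimage would contain just one preimage of the center. But the segment joins two of them.
\end{proof}

\begin{prop}\label{prop:cover}
The space $\cW$ is a complex manifold, possibly empty, and $(x,w)\mapsto w$ is a finite holomorphic covering $\cW\to\Conf_Y$.
\end{prop}

\begin{proof}
The equations of $\cW$ read $H(x)_y=w_{\tau y}-w_{\tau o}$. By Lemma~\ref{lem:H}(2), they define $x$ locally as a holomorphic function of $w$. It remains to check properness. Let $w$ range over a compact subset of $\Conf_Y$. Then $x$ is bounded, by Lemma~\ref{lem:H}(1). The distance $|x_y-x_{y'}|$ is bounded below by (3a) if $\tau y\ne\tau y'$. It is bounded below by (3c) if $\tau y=\tau y'$, because the critical values of $p_x+w_{\tau o}$ are coordinates of $w$.
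\end{proof}

\begin{prop}\label{prop:dense}
The set $\cV^\circ$ is Zariski dense in $\cV$, and every component of $\cV$ has dimension $\#C$.
\end{prop}

\begin{proof}
Drop the requirement $x|_P\in\Conf_P$ from the definition of $\cV$. The resulting affine variety contains $\cV$ as an open subset. It is cut out by $\#P-1$ equations, so its components have dimension at least $\#C$. On it, the vector $v$ of free critical values satisfies $|H(x)|\le2|x|+|v|$, so Lemma~\ref{lem:H}(1) gives
\[
|x|\le c_1(1+|v|^{1/d})
\]
for a constant $c_1$. Therefore $x\mapsto v$ is finite, and each component has dimension $\#C$ and maps onto $\C^C$. At a point with $v=(T,2T,3T,\ldots)$ and $T$ large, we have $|x|<T$. So the open condition defining $\cV^\circ$ holds somewhere on each component.
\end{proof}

\section{Contraction of depths gives an invariant compact set}\label{secn:trap}

In this section and the next, $\Pi$ is admissible.

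\subsection{The compact set}
For distinct $a,b\in P$, let $n(a,b)$ be the least $n\ge0$ such that $\tau^na$ or $\tau^nb$ is critical, or $\tau^{n+1}a=\tau^{n+1}b$. This exists, since two orbits that avoid the critical labels both end at the exceptional fixed label. If $n(a,b)\ge1$, then $\tau a\neq\tau b$ and $n(\tau a,\tau b)=n(a,b)-1$. Put
\[
N:=1+\max n(a,b),\qquad \nu(a,b):=1+n(a,b)/N.
\]

To see the purpose of these weights, call $-\log|u_a-u_b|$ the \emph{depth} of the pair $a,b$ in a configuration $u$. By Lemma~\ref{lem:H}(3), up to a bounded error, pulling back either inherits a depth or halves one, and a halving occurs within $N$ steps. This is the counterpart of the bound on the joint spectral radius in \cite{PP}. The weights $\nu$ make the gain visible in a single step.

Given $R>2$ and $0<\epsilon<1$, set $r:=\frac12\epsilon^{2-1/N}$, so that $\epsilon^{\nu(a,b)}\ge2r$. Define
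\begin{align*}
U&:=\{u\in E_P:\ |u|<R-1,\ \ |u_a-u_b|>\epsilon^{\nu(a,b)}\text{ for }a\ne b\},\\
K&:=\{u\in E_P:\ |u|\le R-2,\ \ |u_a-u_b|\ge2\epsilon^{\nu(a,b)}\text{ for }a\ne b\},\\
\cW_U&:=\{(x,w)\in\cW:\ w|_P\in U,\ \ |w_j|<R,\ \ |w_j-w_a|>r\text{ for }j\in C,\ a\in P\}.
\end{align*}
Then $K$ is a compact subset of the bounded open set $U\subset\cM$.

\begin{prop}\label{prop:trap}
If $R$ is large, and $\epsilon$ is small in terms of $R$, then $\rho(\cW_U)\subset K$. These constants can be chosen so that $U$ and $\cW_U$ contain any given compact subsets of $\cM$ and $\cW$.
\end{prop}

\begin{proof}
Let $(x,w)\in\cW_U$. Since $|H(x)|\le2R$, we have $|x|\le(2c_0R)^{1/d}\le R-2$ for large $R$. Take $L$ from Lemma~\ref{lem:H}(3). If $n(a,b)\ge1$, then (3a) gives
\[
|x_a-x_b|\ge L^{-1}\epsilon^{\nu(\tau a,\tau b)}=L^{-1}\epsilon^{-1/N}\epsilon^{\nu(a,b)}.
\]
Suppose $n(a,b)=0$, so that $\nu(a,b)=1$. All other coordinates of $w$ are farther than $r$ from $w_{\tau a}$. So (3b) if $\tau a\ne\tau b$, and (3c) if $\tau a=\tau b$, gives $L|x_a-x_b|^2\ge r$. That is,
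\[
|x_a-x_b|\ge(2L)^{-1/2}\epsilon^{-1/(2N)}\epsilon^{\nu(a,b)}.
\]
Both bounds exceed $2\epsilon^{\nu(a,b)}$ when $\epsilon$ is small. The last assertion is clear from the definitions.
\end{proof}

We fix such $R$ and $\epsilon$.

\subsection{Lifting discs}
A \emph{holomorphic motion} of $X\subset\rs$ is a family of injections $h_\zeta:X\to\rs$, $\zeta\in\D$, with $h_0$ the inclusion and $h_\zeta(z)$ holomorphic in $\zeta$. S\l odkowski's theorem \cite{slod} states that every holomorphic motion of $X$ extends to one of $\rs$, over the same disc $\D$.

\begin{prop}\label{prop:discs}
Suppose $\alpha:\D\to U$ is holomorphic, $m\in\cW_U$, and $\phi(m)=\alpha(0)$. Then there is a holomorphic map $\widetilde\alpha:\D\to\cW_U$ with $\widetilde\alpha(0)=m$ and $\phi\circ\widetilde\alpha=\alpha$.
\end{prop}

\begin{proof}
For each $\zeta$, the closed discs of radius $r$ about the points $\alpha(\zeta)_a$, $a\in P$, are pairwise disjoint and lie in $\{|z|<R\}$. Moving these discs by translations, and keeping $\rs-\{|z|<R\}$ fixed, is therefore a holomorphic motion. Extend it to a motion $h_\zeta$ of the sphere.

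Write $m=(x,w)$. As $h_\zeta$ is injective, the points $h_\zeta(w_j)$, $j\in C$, stay distinct, stay in $\{|z|<R\}$, and stay outside the moving discs. Together with $\alpha$ they define a holomorphic map $\D\to\Conf_Y$. Its lift through $m$ under the covering of Proposition~\ref{prop:cover} is $\widetilde\alpha$.
\end{proof}

\section{The invariant compact set gives contraction of paths}\label{secn:paths}

A lifted disc is sent by $\rho$ into $K$, so it has room to be enlarged inside $U$. This forces contraction, as in the fixed point theorem of Earle and Hamilton \cite{EH}. To choose lifts continuously, we need a convex and continuous substitute for the Kobayashi metric of $U$.

\subsection{A norm}

\begin{lem}\label{lem:norm}
There are $\theta<1$ and norms $\|\cdot\|_u$ on $E_P$, depending continuously on $u\in U$, such that:
\begin{enumerate}
\item if $\|\xi\|_u<1$, then $\xi$ is a convex combination of vectors $\alpha'(0)$, where $\alpha:\D\to U$ is holomorphic and $\alpha(0)=u$;
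\item $\|\beta'(0)\|_{\beta(0)}\le\theta$ for every holomorphic map $\beta:\D\to K$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\delta>0$ with $\delta(2+\operatorname{diam}K)<\operatorname{dist}(K,E_P-U)$. For $q\in U$, choose $0<\delta_q\le\delta$ so that the ball of radius $2\delta_q$ about $q$ lies in $U$. Let $B_q$ be the convex hull of
\[
\{\xi:|\xi|<\delta_q\}\ \cup\ \{(1+\delta)\beta'(0):\ \beta:\D\to K\text{ holomorphic},\ |\beta(0)-q|<\delta_q\}.
\]
This is a bounded, balanced, convex neighborhood of $0$, so its gauge is a norm $\|\cdot\|^q$.

If $|u-q|<\delta_q$, then each of the displayed vectors is the derivative at $0$ of a disc in $U$ centered at $u$. Indeed, we may use $\zeta\mapsto u+\zeta\xi$ for the first kind, and $u+(1+\delta)(\beta-\beta(0))$ for the second.

Take a partition of unity $(\chi_i)$ on $U$, with $\chi_i$ supported in $\{|u-q_i|<\delta_{q_i}\}$, and set $\|\xi\|_u:=\sum_i\chi_i(u)\|\xi\|^{q_i}$. If $\|\xi\|_u<1$, then $\xi\in B_{q_i}$ for some $i$ with $\chi_i(u)>0$, which proves (1). Statement (2) holds with $\theta=1/(1+\delta)$.
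\end{proof}

\subsection{A rule for lifting}
We must also keep the free critical values from leaving their allowed region. Consider the finitely many holomorphic maps $g:\cW_U\to\Omega_g$ given by
\[
w_j\in\{|z|<R\},\qquad w_j-w_a\in\{r<|z|<2R\},\qquad w_j-w_{j'}\in\{0<|z|<2R\},
\]
where $j\ne j'$ lie in $C$ and $a\in P$. Give each $\Omega_g$ its complete hyperbolic metric, normalized as $|dz|/(1-|z|^2)$ is on $\D$. By Proposition~\ref{prop:cover},
\begin{equation}\tag{$*$}
\parbox{.82\linewidth}{a subset of $\cW_U$ is relatively compact in $\cW_U$ if its image under $\phi$ is relatively compact in $U$ and its image under each $g$ is hyperbolically bounded.}
\end{equation}
Fix $\lambda$ with $\theta<\lambda<1$.

\begin{prop}\label{prop:rule}
There is a locally Lipschitz map assigning to $(m,\xi)\in\cW_U\times E_P$ a tangent vector $\eta=\Theta(m,\xi)\in T_m\cW$, positively homogeneous in $\xi$, such that
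\begin{equation}\label{eqn:rule}
d\phi(\eta)=\xi,\qquad \|d\rho(\eta)\|_{\rho(m)}\le\lambda\|\xi\|_{\phi(m)},\qquad |dg(\eta)|_{\Omega_g}\le2\|\xi\|_{\phi(m)}\ \text{ for all }g.
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $\|\xi\|_{\phi(m)}<1$. Write $\xi=\sum s_i\alpha_i'(0)$ as in Lemma~\ref{lem:norm}(1). Lift each $\alpha_i$ through $m$ by Proposition~\ref{prop:discs}, and put $\eta:=\sum s_i\widetilde\alpha_i'(0)$. Then $d\phi(\eta)=\xi$. Each $\rho\circ\widetilde\alpha_i$ takes values in $K$, so $\|d\rho(\eta)\|_{\rho(m)}\le\theta$. The Schwarz lemma gives $|dg(\eta)|_{\Omega_g}\le1$. After rescaling, we see that for every $m$ and every $\xi\ne0$, some $\eta$ satisfies \eqref{eqn:rule} with strict inequalities.

The coordinates $w$ identify each $T_m\cW$ with $E_P\times\C^C$, and the equation $d\phi(\eta)=\xi$ then says that $\eta=(\xi,\eta_C)$. The strict inequalities are convex conditions on $\eta_C$, and by continuity a given $\eta_C$ keeps satisfying them for nearby $(m,\xi)$. So a smooth partition of unity yields a smooth choice of $\eta_C$ over the product of $\cW_U$ with the Euclidean unit sphere of $E_P$. Extend this choice homogeneously in $\xi$.
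\end{proof}

The next statement is a case of Epstein's transversality theorem \cite{epstein}.

\begin{cor}\label{cor:smooth}
The map $\phi-\rho:\cW\to E_P$ is a submersion at every point of $\cV^\circ$. Hence $\cV^\circ$ is smooth.
\end{cor}

\begin{proof}
Given $m\in\cV^\circ$, choose $U$ with $m\in\cW_U$, and use the norm at $\phi(m)=\rho(m)$. If the image of $d\phi-d\rho$ at $m$ were a proper subspace, some unit vector $\xi$ would be at distance $1$ from it. But $\xi-d\rho(\Theta(m,\xi))$ lies in that image and is within $\lambda$ of $\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:homotopy}}
Proposition~\ref{prop:dense} and Corollary~\ref{cor:smooth} give the algebraic assertions. It remains to show the following, for every $k\ge0$: a continuous map $b\mapsto(m_b,\gamma_b)$ from the closed $k$-ball to $\cE$, sending the boundary into $\cV^\circ$, is homotopic relative to the boundary to a map into $\cV^\circ$.

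First replace each $\gamma_b$ by its Bernstein polynomial of a fixed large degree. This preserves endpoints and constant paths, and the straight-line homotopy stays in $\cM$. So we may assume that $\gamma_b$ depends continuously on $b$ in the $C^1$ topology. Then choose $R$ and $\epsilon$ so that all $m_b$ lie in $\cW_U$ and all $\gamma_b$ lie in $U$.

Given a $C^1$ path $\gamma$ in $U$ and $m\in\cW_U$ with $\phi(m)=\gamma(0)$, define the \emph{lift} of $\gamma$ from $m$ by
\[
\widetilde\gamma'(s)=\Theta(\widetilde\gamma(s),\gamma'(s)),\qquad\widetilde\gamma(0)=m.
\]
We have $\phi\circ\widetilde\gamma=\gamma$ as long as the solution exists. By \eqref{eqn:rule} and $(*)$, the solution stays in a compact subset of $\cW_U$, so it exists on all of $[0,1]$. It is unique, and it depends continuously on $(m,\gamma)$ in the $C^1$ topology. The lift of a constant path is constant.

We now iterate, suppressing $b$ from the notation. Put $\gamma_0:=\gamma$, and let $\widetilde\gamma_0$ be its lift from $m$. Inductively, put
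\[
\gamma_{n+1}:=\rho\circ\widetilde\gamma_n,
\]
and let $\widetilde\gamma_{n+1}$ be its lift from $\widetilde\gamma_n(1)$. This is possible because $\gamma_{n+1}$ lies in $K$, and because the identity $\phi(\widetilde\gamma_n(1))=\rho(\widetilde\gamma_n(0))$ holds for $n=0$ and passes from $n$ to $n+1$. Concatenating the lifts gives a path $M:[0,\infty)\to\cW_U$ with
\begin{equation}\label{eqn:delay}
\phi(M(s+1))=\rho(M(s))\qquad(s\ge0).
\end{equation}

By \eqref{eqn:rule}, the speed of $\gamma_n$ is $O(\lambda^n)$, uniformly in $b$. So the paths $g\circ M$ have uniformly bounded hyperbolic length. Also, $\phi\circ M$ lies in $\gamma([0,1])\cup K$. By $(*)$, all the paths $M$ lie in one compact subset of $\cW_U$. On this set, the length of $\Theta(m,\xi)$ in a fixed Riemannian metric is $O(\|\xi\|_{\phi(m)})$. Hence $M(s)$ converges as $s\to\infty$, uniformly in $b$, and by \eqref{eqn:delay} the limit $M(\infty)$ lies in $\cV^\circ$.

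The desired homotopy is
\[
s\longmapsto\bigl(M(s),\ t\mapsto\phi(M(s+t))\bigr),\qquad s\in[0,\infty].
\]
It takes values in $\cE$ by \eqref{eqn:delay}. It starts at $(m,\gamma)$, ends in $\cV^\circ$, and is stationary when $\gamma$ is constant. \qed

\section{Connectedness of the model}\label{secn:conn}

In this section, $\Pi$ is periodic and $C\neq\emptyset$. By Theorem~\ref{thm:homotopy} and Proposition~\ref{prop:dense}, Theorem~\ref{thm:main} follows from the next statement.

\begin{prop}\label{prop:conn}
The space $\cE$ is nonempty and path connected.
\end{prop}

Since $\tau$ is a permutation, the equations $H(x)_y=w_{\tau y}-w_{\tau o}$ determine $w$ as a linear function of $H(x)$. They identify $\cW$ with $H^{-1}(\Conf_Y)$, a nonempty Zariski open subset of $\cM\times\C^C\subset E_Y$. The maps $\phi$ and $\rho$ extend to polynomial maps $E_Y\to E_P$. Here $\rho$ is the projection, and
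\[
\phi(x)_{\tau a}-\phi(x)_{\tau b}=H(x)_a-H(x)_b.
\]

\begin{lem}\label{lem:loop}
For any distinct $a,b\in P$, there is a loop in $\cW$ whose image under $\phi$ is null-homotopic in $\cM$, and whose image under $\rho$ is freely homotopic to a meridian of the diagonal $\{u_a=u_b\}$.
\end{lem}

We first deduce the proposition from the lemma. The spaces $\cW$ and $\cM$ are nonempty and connected, so $\cE\ne\emptyset$. Dragging $m$ along a path $\ell$ in $\cW$ moves $(m,\gamma)$ continuously to
\[
\bigl(\ell(1),\ (\phi\circ\ell)^{-1}\cdot\gamma\cdot(\rho\circ\ell)\bigr).
\]
So every path component of $\cE$ contains a point over a fixed basepoint $m_0\in\cW$. Dragging along a loop in $\ker\phi_*$ replaces $\gamma$ by $\gamma\cdot(\rho\circ\ell)$, up to homotopy. It therefore suffices to show that
\[
\rho_*(\ker\phi_*)=\pi_1(\cM,\rho(m_0)).
\]
Now $\rho_*$ is surjective, because $\cW$ is Zariski open in $\cM\times\C^C$. Hence $\rho_*(\ker\phi_*)$ is a normal subgroup. By Lemma~\ref{lem:loop}, it contains a meridian of each diagonal. These meridians normally generate $\pi_1(\cM)$, since $E_P$ is simply connected. This proves Proposition~\ref{prop:conn}.

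\begin{proof}[Proof of Lemma \ref{lem:loop}]
We let a free critical point collide with $a$ and $b$. Choose $j\in C$, and let $x^*$ be a generic point of the subspace $\{x_a=x_b=x_j\}$. By Lemma~\ref{lem:H}(1), the coordinates of $x^*$ and of $H(x^*)$ coincide only among the labels $a,b,j$.

Take a small ball $O$ about $x^*$. Then $\rho(O)$ lies in a ball meeting only the diagonal $\{u_a=u_b\}$, and $\phi(O)$ lies in a ball meeting only $\{u_{\tau a}=u_{\tau b}\}$. Put $\Delta:=H_a-H_b$. The set $O\cap\cW$ is connected, and the winding numbers of $x_a-x_b$ and of $\Delta$ define a homomorphism
\[
\pi_1(O\cap\cW)\to\Z^2.
\]
We need $(1,0)$ to lie in its image. A meridian of $\{x_a=x_b\}$ is sent to a pair with first entry $1$. So it is enough to realize $(0,1)$.

Substituting $s=x_b+t(x_a-x_b)$ in the integral for $\Delta$, we find
\[
\Delta=(x_a-x_b)^{e(a)+e(b)-1}\,h(x),
\]
where $h$ is the polynomial
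\[
h(x)=d\int_0^1(t-1)^{e(a)-1}\,t^{e(b)-1}\prod_{y\ne a,b}\bigl(x_b+t(x_a-x_b)-x_y\bigr)^{e(y)-1}dt.
\]
On $\{x_a=x_b\}$, it is a nonzero multiple of $\prod_{y\ne a,b}(x_b-x_y)^{e(y)-1}$. So $h$ does not vanish identically on this diagonal, while $h(x^*)=0$ because $e(j)\ge2$. Nor does $h$ vanish identically on any other diagonal, since $H$ maps that diagonal onto itself.

Thus $\{h=0\}$ has an irreducible component through $x^*$ which is not a diagonal. A generic point of this component in $O$ lies in $\Conf_Y$. There $x_a\neq x_b$, and $\Delta$ vanishes to first order by Lemma~\ref{lem:H}(2). A small meridian at this point is sent to $(0,1)$.
\end{proof}

\section{Deformation spaces and rational maps}\label{secn:cors}

\subsection{Proof of Corollary \ref{cor:def}}
Let $m\in\cV^\circ$ be the point corresponding to $f$. Let $\widetilde\cW$ be the universal cover of the component of $\cW$ containing $m$, and $\widetilde\cM$ that of $\cM$. Both are contractible, because configuration spaces of the plane are aspherical \cite{FN} and $\cW$ covers $\Conf_Y$. Lift $\phi$ and $\rho$ to maps $\widetilde\phi,\widetilde\rho:\widetilde\cW\to\widetilde\cM$ that agree at a point over $m$, and put $D:=\{\widetilde\phi=\widetilde\rho\}$.

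Let $\widetilde\cE$ be the space of pairs consisting of a point of $\widetilde\cW$ and a path in $\widetilde\cM$ from its image under $\widetilde\phi$ to its image under $\widetilde\rho$. It is weakly contractible, since it fibers over $\widetilde\cW$ with contractible fibers. It covers a component of $\cE$, and the preimage of $\cV^\circ$ in it is $D$. Lifting the homotopies of Theorem~\ref{thm:homotopy} shows that $D\hookrightarrow\widetilde\cE$ is a weak equivalence. As $D$ is a manifold, it is contractible.

So $D$ is the universal cover of the component of $\cV^\circ$ through $m$. An element $g\in\pi_1(\cW,m)$ carries a point of $D$ into $D$ exactly when $\phi_*g=\rho_*g$. This identifies the fundamental group.

Finally, $\C^*$ acts on $\cM$ by scaling, and on $\cW$ by $t\cdot(x,w)=(tx,t^dw)$. These actions lift, through the exponential, to free actions of $\C$ on the universal covers. The quotients are $\Teich(\rs,A)$ and $\Teich(\rs,B)$, and on them $\widetilde\phi$ and $\widetilde\rho$ induce the forgetful map and the pullback map; compare \cite{koch,HK}. For $s\in\C$ we have
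\[
\widetilde\phi(s\cdot\widetilde m)=(ds)\cdot\widetilde\phi(\widetilde m),\qquad
\widetilde\rho(s\cdot\widetilde m)=s\cdot\widetilde\rho(\widetilde m).
\]
Since $d\ne1$, each orbit over a point of $\Def^B_A(f)$ meets $D$ in exactly one point, which depends continuously on the orbit. So $\Def^B_A(f)$ is homeomorphic to $D$. \qed

\subsection{Proof of Corollary \ref{cor:rat}}
For $n=1$, conjugating $c$ to $0$ makes the conditions linear in the coefficients of $f$. So suppose $n\ge2$, and conjugate so that $c=0$ and $f(0)=1$. Then
\[
f=1+z^2F/G,\qquad\deg F\le d-2,\quad\deg G\le d.
\]
Let $\mathcal P$ be the projective space of pairs $(F,G)$. Call a common zero of $z^2F$ and $G$, viewed as binary forms of degree $d$, a \emph{hole}. The maps of degree $d$ form the open set $\mathcal X\subset\mathcal P$ of pairs without holes. It suffices to show that
\[
\Sigma:=\{f\in\mathcal X:\ 0\text{ has exact period }n\}
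\]
is irreducible. The exact period of $0$ is locally constant on $\{f^n(0)=0\}$, because attracting cycles persist. So $\Sigma$ is a closed hypersurface in $\mathcal X$.

Let $\mathcal L\subset\mathcal P$ be the linear subspace on which $G$ is constant, so that $\mathcal L\cap\mathcal X$ consists of polynomials. Let $\Pi$ be the portrait with one $n$-cycle, whose only critical label $o$ has weight two, and with $d-2$ free labels of weight two. Conjugation by scaling maps its variety $\cV$ onto $\Sigma\cap\mathcal L$. Since $d\ge3$, Theorem~\ref{thm:main} shows that $\Sigma\cap\mathcal L$ is irreducible.

The set $\mathcal L-\mathcal X$ is the union of the hyperplanes $\{G=0\}$ and $\{\deg F<d-2\}$ of $\mathcal L$. We claim that the closure of $\Sigma$ contains neither. If $f_i\in\mathcal X$ tends to $(F,G)$, then $f_i\to1+z^2F/G$ locally uniformly away from the holes.
\begin{itemize}
\item Take $G=0$, $\deg F=d-2$ and $F(1)\ne0$. The limit map is the constant $\infty$, and neither $1$ nor $\infty$ is a hole. So $f_i^n(0)=f_i^{n-1}(1)\to\infty$.
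\item Take $G=F=1$. The limit map is $1+z^2$, and the only hole is $\infty$. So $f_i^n(0)$ tends to a number that is at least $1$.
\end{itemize}
In both cases $f_i\notin\Sigma$ for large $i$, which proves the claim.

The closure of a component of $\Sigma$ is a hypersurface in $\mathcal P$, so it contains an irreducible hypersurface of $\mathcal L$. By the claim, the latter meets $\mathcal X$, and so it is the closure of $\Sigma\cap\mathcal L$. Thus every component of $\Sigma$ contains $\Sigma\cap\mathcal L$.

It remains to find a smooth point of $\Sigma$ on $\mathcal L$. By Corollary~\ref{cor:smooth}, the equations $f_x(x_a)=x_{\tau a}$, $a\ne o$, have maximal rank at a point of $\cV^\circ$. Eliminating $x_{\tau^2o},\ldots,x_{\tau^{n-1}o}$ leaves the single equation $f_x^n(0)=0$, which therefore has nonzero differential. So $f\mapsto f^n(0)$ has nonzero differential at the corresponding point of $\Sigma\cap\mathcal L$, and only one component of $\Sigma$ passes through it. \qed

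\section{Examples}\label{secn:ex}

\begin{ex}[Cubic polynomials, period two]
Here both sides of Corollary~\ref{cor:def} can be computed by hand. Let $0$ and $b$ form the cycle, with $0$ critical, and let $c$ be the free critical point. Then $p_x=z^3-\frac32cz^2$, and $\cV$ is the conic $b(\frac32c-b)=1$, a copy of $\C^*$. The space $\cW$ is the complement in $\C^2$ of the five lines
\[
b=0,\quad 2b=3c,\quad c=0,\quad b=c,\quad 2b=-c.
\]
The last three meet $\cV$ in two points each, so $\pi_1(\cV^\circ)$ is free of rank $7$.

On the other hand, $\pi_1(\cW)$ is the product of $\Z$ with a free group of rank $4$. The subgroup on which $\phi_*=\rho_*$ is the kernel of the winding number of $\phi/\rho=b(\frac32c-b)$. This winding number is $2$ on a generator of the center, and $1$ on a meridian of $\{b=0\}$. So the kernel is isomorphic to a subgroup of index two in the free factor, and it too is free of rank $7$.
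\end{ex}

\begin{ex}[A free label is needed]
Let $d=2$, let $P$ be a cycle of length three containing the critical label, and let $C=\emptyset$. Then $\cV$ has three points: the rabbit, the corabbit and the airplane. Theorem~\ref{thm:homotopy} says that $\cE$ has three components, in agreement with the three classes in the twisted rabbit problem \cite{BN}.
\end{ex}

\begin{ex}[Admissibility is needed]
Let $d=2$, and let $P$ consist of three fixed labels, of which $o$ is critical. Then $f_x=z^2$, which has only two finite fixed points, so $\cV=\emptyset$. But $\cW=\{(a,b):ab(a^2-b^2)\ne0\}$ is nonempty, and so is $\cE$. Thus Theorem~\ref{thm:homotopy} fails for this portrait.
\end{ex}

\end{document}
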